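\documentclass{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}


\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\D{\mathcal{D}}
\def\ddb{i\partial\bar\partial}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Simply connected K\"ahler manifolds with uniformly pinched negative holomorphic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\geq 2$, we construct compact simply connected K\"ahler manifolds whose holomorphic sectional curvature lies between $-1$ and $-1/5$. Hence, the pinching constant which forces an infinite fundamental group does not tend to zero as the dimension grows. We also obtain a pinching independent of the dimension for the fundamental group of any projective manifold.
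\end{abstract}

This article is about the influence of holomorphic pinching on the fundamental group. Let $M$ be a compact connected K\"ahler manifold of complex dimension $n$ and let $H$ be its holomorphic sectional curvature. Given $0<\delta\leq 1$, we say that $M$ is {\it $\delta$-pinched} if, after multiplying the metric by a constant, the inequalities
$$
-1\leq H\leq -\delta
$$
hold at every point and in every direction.

Two facts frame the subject. On the one hand, a good pinching of $H$ controls the Riemannian sectional curvature. By the work of Berger \cite{Be60} and of Bishop and Goldberg \cite{BiGo63}, the above inequalities imply that all sectional curvatures are at most $(2-3\delta)/4$. So, in any dimension, a $\frac23$-pinched manifold is aspherical and its fundamental group is infinite.

On the other hand, negativity alone has no such effect. Answering a question of Yau \cite[Problem 35]{Ya82}, Mohsen \cite{Mo22} has constructed simply connected complete intersections of every dimension $n\geq 2$ with negative holomorphic bisectional curvature, and in particular with $H<0$. Each of them is $\delta$-pinched for some $\delta>0$, but the construction gives no control of $\delta$ as $n$ varies. Products of copies of one surface and one threefold are $(c/n)$-pinched for some $c>0$, and we know of no better bound in the literature. Recent constructions of negatively curved manifolds, such as \cite{BrGa26} and \cite{Xi26}, do not provide one.

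It is then natural to ask whether this decay is necessary. In other words, for a fixed $\delta>0$, must a $\delta$-pinched manifold of sufficiently large dimension have an infinite fundamental group? Our main result is a negative answer, with an explicit constant.

\begin{thm}\label{main}
For every $n\geq 2$ and every $\varepsilon>0$, there exists a compact simply connected K\"ahler manifold $M$ of dimension $n$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{pinching}
Its holomorphic sectional curvature satisfies $-1\leq H\leq -\frac15$.
\item\label{symmetric}
Its volume is at least $1/\varepsilon$, and its metric is locally symmetric on an open subset of volume at least $(1-\varepsilon)\vol(M)$.
\end{enumerate}
\end{thm}

Remark. These manifolds are projective, with ample canonical bundle, by the theorem of Wu--Yau \cite{WuYa16} and Tosatti--Yang \cite{ToYa17}. On a given compact complex manifold, the K\"ahler metrics with $H\leq -\frac15$ have bounded volume, by the Schwarz lemma \cite{Ro80}. Therefore Theorem \ref{main} provides infinitely many complex manifolds in each dimension.

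\medskip

Let $\delta_n$ be the supremum of the numbers $\delta$ for which a simply connected $\delta$-pinched manifold of dimension $n$ exists. Theorem \ref{main} and the bound on sectional curvature recalled above determine $\delta_n$ up to an absolute factor:

\begin{cor}\label{threshold}
For every $n\geq 2$, we have $\frac15\leq\delta_n\leq\frac23$.
\end{cor}

We do not determine the exact value of $\delta_n$. Also, our metrics do not have negative bisectional curvature, because the symmetric space in Theorem \ref{main}\ref{symmetric} has rank two.

\medskip

Our second result extends the uniform pinching to other fundamental groups.

\begin{thm}\label{groups}
Let $Y$ be a connected complex projective manifold. There exists $\delta>0$ such that, for every $n\geq 2$, some $\delta$-pinched compact K\"ahler manifold of dimension $n$ has the same fundamental group as $Y$.
\end{thm}

The manifolds of Theorem \ref{main} are quotients of the Lie ball by cocompact groups generated by reflections. The Lie ball has rank two in every dimension. The rank is large enough for the normal subgroup theorem of Margulis, so that reflections with very distant mirrors can generate a lattice. It is also bounded, so that the pinching of the symmetric metric does not depend on the dimension. The quotient metric has cone angle $\pi$ along the mirrors, which amounts to concentrated {\it positive} curvature. The main work is to replace it, near each mirror, by a smooth metric with $H<0$.

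The idea of changing a symmetric metric in a wide tube around a totally geodesic submanifold comes from the study of branched covers in rank one: see Mostow--Siu \cite{MoSi80}, Gromov--Thurston \cite{GrTh87}, Zheng \cite{Zh96}, Fine--Premoselli \cite{FiPr20} and Guenancia--Hamenst\"adt \cite{GuHa25}. Those covers are aspherical. It is also a known phenomenon that elements with fixed points can make an arithmetic quotient simply connected: see \cite{GHS09} for orthogonal modular varieties and \cite{Sz26} for quotients of fake quadrics. Our local model is a domain studied by Ghosh and Zwonek \cite{GhZw23}. For $n=2$ it is the symmetrized bidisc, whose Bergman metric has negatively pinched holomorphic sectional curvature by a theorem of Cho and Yuan \cite{ChYu20}. We use another metric, given by one formula in all dimensions.

\medskip

Section \ref{tools} describes the Lie ball and states the local result, Theorem \ref{folding}. Sections \ref{proof main} and \ref{proof groups} deduce Theorems \ref{main} and \ref{groups} from it. The local result is proved in Section \ref{proof folding}.

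\section{Folding the Lie ball}\label{tools}

\subsection{Curvature and potentials}

Let $\omega=\ddb\varphi$ be a K\"ahler form, written in local coordinates. Subscripts denote derivatives, and a tangent vector $\zeta$ of type $(1,0)$ is regarded as a constant vector field. Its norm is given by $\|\zeta\|^2=\varphi_{\zeta\bar\zeta}$. At a point where the matrix $(\varphi_{j\bar k})$ is diagonal, we set:
\begin{equation}\label{kappa}
\kappa(\zeta)=\frac{1}{2\|\zeta\|^4}\left(\varphi_{\zeta\zeta\bar\zeta\bar\zeta}-\sum_j\frac{|\varphi_{\zeta\zeta\bar j}|^2}{\varphi_{j\bar j}}\right).
\end{equation}
By the usual formula for the curvature tensor of a K\"ahler metric, $\kappa$ equals $-H$ up to a positive universal factor. The normalization is such that the potential $-\log(1-|z|^2)$ on the unit disk gives $\kappa=1$. Multiplying $\omega$ by $c>0$ divides $\kappa$ by $c$.

\subsection{The Lie ball and its mirrors}\label{lie ball}

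Fix $n\geq2$. Let $V$ be a real vector space with a symmetric bilinear form $\la .,.\ra$ of signature $(2,n)$, which we extend bilinearly to $V_\C$. The set
$$
\{[Z]\in P(V_\C),\ \la Z,Z\ra=0,\ \la Z,\bar Z\ra>0\}
$$
has two components, exchanged by complex conjugation. The {\it Lie ball} $\D$ is one of them. We endow it with the K\"ahler form
$$
\omega_0=-\ddb\log\nu,\qquad \nu=\la Z,\bar Z\ra .
$$
This is the Hermitian symmetric space of type IV and dimension $n$. In particular it is complete and simply connected, with non-positive sectional curvature. Distances in $\D$ are measured with $\omega_0$. The subgroup $G\subset O(V)$ which preserves $\D$ acts on it properly and transitively, by holomorphic isometries.

Represent a point of $\D$ by a vector $Z_0$ with $\la Z_0,\bar Z_0\ra=1$. The orthogonal complement of the plane spanned by $\re Z_0$ and $\im Z_0$ is negative definite. We identify it with $\R^n$ in such a way that $\la z,z'\ra=-z\cdot z'$, where $z\cdot z'=\sum z_jz'_j$. For $z\in\C^n$ near $0$, the formula
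$$
z\mapsto \left[Z_0+z+\tfrac12(z\cdot z)\bar Z_0\right]
$$
defines a chart of $\D$, which we call a {\it centered chart}. In every centered chart:
$$
\nu=1-|z|^2+\tfrac14|z\cdot z|^2,\qquad
-\log\nu=|z|^2+\tfrac12|z|^4-\tfrac14|z\cdot z|^2+O(|z|^6).
$$
Hence, by (\ref{kappa}), the form $\omega_0$ satisfies $\frac12\leq\kappa\leq1$. We will use the multiple
$$
\omega_\infty=\tfrac32\,\omega_0,
$$
which satisfies $\frac13\leq\kappa\leq\frac23$.

\begin{defn}
A {\it root} is a vector $e\in V$ such that $\la e,e\ra=-1$. Its {\it reflection} is the map $\sigma_e(x)=x+2\la x,e\ra e$ and its {\it mirror} is the hypersurface
$$
\Delta_e=\{[Z]\in\D,\ \la Z,e\ra=0\}.
$$
\end{defn}

The mirror is non-empty, since $e^\perp$ contains a positive definite plane. Hence $\sigma_e$ belongs to $G$. Its fixed point set in $\D$ is $\Delta_e$, which is therefore a complete connected totally geodesic submanifold. By Witt's theorem, $G$ is transitive on the pairs formed by a root and a point of its mirror.

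Write $Z=W+we$ with $W\in e^\perp_\C$ and $w\in\C$. The equation $\la Z,Z\ra=0$ becomes $w^2=\la W,W\ra$. So the projection $[Z]\mapsto[W]$ is a double cover from the quadric to $P(e^\perp_\C)$, ramified along $\{w=0\}$, with deck transformation $\sigma_e$. It identifies the quotient
$$
\Omega_e=\D/\{1,\sigma_e\}
$$
with an open subset of $P(e^\perp_\C)$. In particular, $\Omega_e$ is a complex manifold.

\subsection{Folding theorem}

Here is the local result on which the paper rests.

\begin{thm}\label{folding}
There exist a number $R>0$ and, for every root $e$, a smooth K\"ahler form $\theta_e$ on $\Omega_e$ with the following properties, where $\widetilde\theta_e$ denotes the pull-back of $\theta_e$ to $\D$.
\begin{enumerate}
\item
The form $\theta_e$ satisfies $\frac5{16}\leq\kappa\leq\frac{25}{16}$.
\item
We have $\widetilde\theta_e=\omega_\infty$ at every point whose distance to $\Delta_e$ is at least $R$.
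\item
We have $\gamma^*\widetilde\theta_{\gamma e}=\widetilde\theta_e$ for every $\gamma\in G$.
\end{enumerate}
\end{thm}

Property 3 with $\gamma=-1$ shows that $\widetilde\theta_e$ depends only on the reflection $\sigma_e$. The proof of Theorem \ref{folding} is postponed to Section \ref{proof folding}.

\medskip

In order to pass from $\Omega_e$ to compact manifolds, we need two classical results. The first is the normal subgroup theorem of Margulis \cite[Chapter IV]{Ma91} and the second is due to Armstrong \cite{Ar68}.

\begin{thm}\label{margulis}
Let $\Lambda$ be an irreducible lattice in a connected semisimple Lie group with finite center, no compact factor and real rank at least two. Then every infinite normal subgroup of $\Lambda$ has finite index.
\end{thm}

\begin{thm}\label{armstrong}
Let $\Gamma$ be a group of homeomorphisms acting properly discontinuously on a connected, simply connected manifold $X$. Then $\pi_1(X/\Gamma)$ is the quotient of $\Gamma$ by the subgroup generated by the elements which have a fixed point.
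\end{thm}

\section{Proof of Theorem \ref{main}}\label{proof main}

\subsection{Lattices generated by distant reflections}

\begin{prop}\label{lattice}
For every $L>0$, there exists a cocompact discrete subgroup $\Gamma\subset G$ such that:
\begin{enumerate}
\item
$\Gamma$ is generated by reflections $\sigma_e$.
\item
Every element of $\Gamma\setminus\{1\}$ which has a fixed point in $\D$ is a reflection $\sigma_e$.
\item
The mirrors of two distinct reflections of $\Gamma$ are at distance at least $3L$.
\item
The volume of $\D/\Gamma$ is at least half the volume of a ball of radius $L$ in $\D$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $V=\R^{n+2}$ with the quadratic form
$$
\sqrt2\,x_1^2+3\sqrt2\,x_2^2-x_3^2-\dots-x_{n+2}^2 .
$$
Let $\Gamma_0$ be the group of matrices in $G$ with entries in $\Z[\sqrt2]$. The Galois conjugate of the form is negative definite. Hence $\Gamma_0$ is a cocompact lattice in $G$ (\cite{BoHC62}, \cite{MoTa62}). If $n\geq3$, the Lie algebra of $G$ is simple. If $n=2$, the discriminant $6$ is not a square in $\Q(\sqrt2)$, so the special orthogonal group of the form is almost simple over this field. In both cases the lattice is irreducible, and the real rank of $G$ is two.

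For an integer $\ell>2n+2$, let $\Lambda\subset\Gamma_0$ be the subgroup of matrices congruent to $1$ modulo $\ell$. It is normal and has finite index. We claim that, if $\ell$ is large enough, then:
\begin{equation}\label{displacement}
\dist(x,\gamma x)>6L\qquad\mbox{for all }x\in\D\mbox{ and all }\gamma\in\Lambda\setminus\{1\}.
\end{equation}
Indeed, let $K\subset\D$ be a compact subset with $\Gamma_0K=\D$. Only finitely many elements of $\Gamma_0$ move a point of $K$ by at most $6L$. For large $\ell$, none of them except $1$ lies in $\Lambda$. Since $\Lambda$ is normal in $\Gamma_0$, the claim follows. We fix such an $\ell$.

The last basis vector $e_0$ is a root. Its reflection $\sigma={\rm diag}(1,\dots,1,-1)$ lies in $\Gamma_0$ and, by (\ref{displacement}), not in $\Lambda$. Hence $\Lambda'=\Lambda\cup\sigma\Lambda$ is a group containing $\Lambda$ with index two.

\medskip

Let $\gamma\in\Lambda'\setminus\{1\}$ fix a point $[Z]\in\D$. By (\ref{displacement}), we have $\gamma\in\sigma\Lambda$ and $\gamma^2=1$. Let $j$ be the multiplicity of the eigenvalue $-1$ of $\gamma$. The traces of $\gamma$ and $\sigma$ are the integers $n+2-2j$ and $n$. They are congruent modulo $\ell$, and $|2-2j|<\ell$, so $j=1$. The vectors $\re Z$ and $\im Z$ are independent, so $\gamma Z=-Z$ is impossible and $\gamma Z=Z$. The eigenline of $-1$ is then orthogonal to the positive definite plane spanned by $\re Z$ and $\im Z$. Therefore it is spanned by a root $e$, and $\gamma=\sigma_e$.

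Now let $\gamma\neq\gamma'$ be two reflections in $\Lambda'$, and let $x$, $x'$ be points of their mirrors. Both reflections lie in $\sigma\Lambda$, so $\gamma'\gamma\in\Lambda\setminus\{1\}$ and:
$$
6L<\dist(x,\gamma'\gamma x)=\dist(x,\gamma'x)\leq2\dist(x,x').
$$

Let $\Gamma$ be the subgroup generated by all the reflections in $\Lambda'$. We have proved properties 1, 2 and 3. Let us show that $\Gamma$ has finite index in $\Lambda'$.

The group $\Lambda$ is cocompact and the distance to $\Delta_{e_0}$ is unbounded on $\D$. So some $\lambda\in\Lambda$ does not preserve $\Delta_{e_0}$. Then $\sigma\lambda\sigma\lambda^{-1}$ is a non-trivial element of $\Gamma\cap\Lambda$. It has infinite order, by (\ref{displacement}) and Cartan's fixed point theorem. Thus $\Gamma$ is an infinite normal subgroup of $\Lambda'$. Let $G^0$ be the identity component of $G$, which has finite index. Theorem \ref{margulis}, applied to $\Gamma\cap G^0\subset\Lambda'\cap G^0$, shows that $\Gamma$ has finite index in $\Lambda'$. In particular, $\Gamma$ is cocompact.

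Finally, a ball of radius $L$ embeds in $\D/\Lambda$ by (\ref{displacement}), and
$$
\vol(\D/\Gamma)\geq\vol(\D/\Lambda')=\tfrac12\vol(\D/\Lambda).
$$
This gives property 4.
\end{proof}

\subsection{The manifold and its metric}

This subsection establishes Theorem \ref{main}\ref{pinching}.

\medskip

Let $R$ be given by Theorem \ref{folding}. Choose $L>R$, take a group $\Gamma$ as in Proposition \ref{lattice}, and set
$$
M=\D/\Gamma .
$$
This space is compact. The stabilizer in $\Gamma$ of a point of $\D$ is either trivial or of the form $\{1,\sigma_e\}$, because distinct mirrors are disjoint. Hence $M$ is locally isomorphic to $\D$ or to some $\Omega_e$, so it is a complex manifold. Since $\Gamma$ is generated by elements with fixed points, $M$ is simply connected by Theorem \ref{armstrong}.

The open $L$-neighborhoods of the mirrors of $\Gamma$ are pairwise disjoint and form a locally finite family. Define a form $\widetilde\omega$ on $\D$ as follows. It equals $\widetilde\theta_e$ on the $L$-neighborhood of $\Delta_e$, for every reflection $\sigma_e\in\Gamma$, and it equals $\omega_\infty$ elsewhere. This form is smooth and closed by property 2 of Theorem \ref{folding}, and it is $\Gamma$-invariant by property 3.

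Therefore $\widetilde\omega$ descends to a form $\omega$ on $M$, which is locally equal to $\omega_\infty$ or to some $\theta_e$. So $\omega$ is a smooth K\"ahler form on the whole of $M$, including the image of the mirrors. Since $[\frac13,\frac23]\subset[\frac5{16},\frac{25}{16}]$, it satisfies
$$
\frac5{16}\leq\kappa\leq\frac{25}{16}.
$$
After multiplication of $\omega$ by a universal constant, we get $-1\leq H\leq-\frac15$.

\subsection{Volume of the tubes}

This subsection establishes Theorem \ref{main}\ref{symmetric}. We keep $n$ and $R$ fixed and we let $L$ tend to infinity.

\medskip

For $0<a\leq L$, let $M_a\subset M$ be the image of the closed $a$-neighborhoods of the mirrors. We denote by $\vol_\infty$ the measure induced by $\omega_\infty$.

The mirror $\Delta_e$ is complete and totally geodesic, and $\D$ has non-positive curvature. So the normal exponential map of $\Delta_e$ is a diffeomorphism onto $\D$ with Jacobian at least $1$. The integral $\mu(a)$ of this Jacobian over a normal disk of radius $a$ depends neither on the root nor on the center of the disk, by the transitivity noted in Section \ref{lie ball}. Moreover $\mu(a)\geq\pi a^2$. The tubes of radius $L$ are disjoint, so integration over the mirrors modulo $\Gamma$ gives:
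$$
\frac{\vol_\infty(M_R)}{\vol_\infty(M)}\leq\frac{\vol_\infty(M_R)}{\vol_\infty(M_L)}=\frac{\mu(R)}{\mu(L)}.
$$
The right-hand side tends to $0$.

The stabilizer of $e$ in $G$ preserves $\widetilde\theta_e$ and acts cocompactly on the closed $R$-neighborhood of $\Delta_e$. Hence $\widetilde\theta_e^{\,n}\leq C\omega_\infty^n$, for a constant $C$ independent of $e$ and $L$. On $M\setminus M_R$, the form $\omega$ equals $\omega_\infty$, so it is locally symmetric. Therefore the proportion of the $\omega$-volume of $M$ occupied by $M_R$ tends to $0$. The volume of $M\setminus M_R$ tends to infinity, by property 4 of Proposition \ref{lattice}. This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{groups}}\label{proof groups}

We use the following result of Mohsen \cite[Theorem 1(d)]{Mo22}. Let $X$ be a projective manifold of dimension at least $3d$, with a Hermitian metric and an ample line bundle. Then $X$ contains a smooth complete intersection of dimension $d$, cut out by sections of a large power of the bundle, whose induced metric has negative holomorphic sectional curvature.

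Apply this result to $X=Y\times\C P^9$ with a K\"ahler metric, for $d=2$ and $d=3$. We obtain a K\"ahler surface $S_2$ and a K\"ahler threefold $S_3$. By the Lefschetz theorem, both are connected with fundamental group $\pi_1(Y)$. By compactness, after scaling, both satisfy $-1\leq H\leq-\delta_0$ for some $0<\delta_0\leq\frac15$.

For $n\geq4$, let $M$ be a manifold of dimension $n-2$ given by Theorem \ref{main}. The product $S_2\times M$ has fundamental group $\pi_1(Y)$. For a unit tangent vector $(\zeta_1,\zeta_2)$ of the product:
$$
H(\zeta_1,\zeta_2)=\|\zeta_1\|^4H(\zeta_1)+\|\zeta_2\|^4H(\zeta_2),
\qquad \tfrac12\leq\|\zeta_1\|^4+\|\zeta_2\|^4\leq1 .
$$
Hence Theorem \ref{groups} holds with $\delta=\delta_0/2$.

\section{Proof of Theorem \ref{folding}}\label{proof folding}

We first write down an explicit metric on $\Omega_e$ and bound its curvature. Then we show that it is asymptotic to $\omega_\infty$ far from the mirror, and we cut off the difference.

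\subsection{The model potential}\label{model}

Fix a root $e$. For $W\in e^\perp_\C$, set:
$$
h=\la W,\bar W\ra,\qquad q=\la W,W\ra .
$$
If $[W+we]\in\D$, then $w^2=q$ and $\nu=h-|q|$. So $h>|q|$ on the cone over $\Omega_e$, and the following two functions are smooth on this cone:
$$
\rho=\sqrt{h^2-|q|^2},\qquad
\varphi=-3\log\rho+2\log\frac{h+\rho}{2}.
$$
We have $\varphi(cW)=\varphi(W)-\log|c|^2$ for $c\in\C^*$. Hence
$$
\omega_e=\ddb\varphi
$$
is a well-defined smooth closed form on $\Omega_e$.

\medskip

We now choose coordinates adapted to a given point $[W]\in\Omega_e$. After multiplying $W$ by a unit complex number, we have $q\geq0$. Then $\re W$ and $\im W$ are orthogonal, and their squares are $(h+q)/2$ and $(h-q)/2$, which are positive. So $W=a_1f_1+ia_2f_2$, where $f_1$, $f_2$ are orthonormal and $a_1\geq a_2>0$. Setting $W_0=(f_1+if_2)/\sqrt2$, we get:
\begin{equation}\label{normal form}
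[W]=[W_0+u\bar W_0],\qquad u=\frac{a_1-a_2}{a_1+a_2}\in[0,1).
\end{equation}
The orthogonal complement of $f_1,f_2$ in $e^\perp$ is negative definite. We identify it with $\R^{n-1}$ as in Section \ref{lie ball}. In the affine chart
$$
(u,v)\in\C\times\C^{n-1}\mapsto[W_0+u\bar W_0+v],
$$
we have:
$$
h=1+|u|^2-|v|^2,\qquad q=2u-m,\qquad\mbox{where } m=v\cdot v .
$$
Thus it is enough to study $\omega_e$ in this chart, at the points $(u,0)$ with $0\leq u<1$.

\subsection{Curvature of the model}

We use the notations
$$
s=|u|^2,\qquad \eta=1-s,\qquad p=1+5s .
$$

\begin{lem}\label{curvature}
The form $\omega_e$ is K\"ahler. More precisely, let $\zeta=(\xi,v)$ be a tangent vector at the point $(u,0)$, with $0\leq u<1$. Then $\|\zeta\|^2=x+y$, where
$$
x=\frac{3|\xi|^2}{\eta^2},\qquad y=\frac{p|v|^2}{\eta^2}.
$$
If $\|\zeta\|=1$, then there are $\tau\in[0,1]$ and $\vartheta\in\R$ such that:
\begin{equation}\label{formula}
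\begin{split}
\kappa(\zeta)=\frac{x^2}{3}
&+\left(\frac43+\frac{10\eta^2}{3p^2}-\frac{4u\tau\cos\vartheta}{p}\right)xy\\
&+\left(\frac{1+18s+5s^2}{p^2}-\frac{2(1+2s)\tau^2}{3p}\right)y^2 .
\end{split}
\end{equation}
\end{lem}

Notice that the dimension does not appear in (\ref{formula}).

\begin{proof}
We expand $\varphi$ in powers of $v$, for a complex number $u$ with $|u|<1$. Set:
$$
A=(1+s)|v|^2-\bar um-u\bar m,\qquad
A'=2|v|^2-\bar um-u\bar m,\qquad
S=|v|^4-|m|^2 .
$$
Then $\rho^2=\eta^2-2A+S$ and $A'=A+\eta|v|^2$. Modulo terms of order at least six in $v$, we obtain:
\begin{eqnarray*}
\log\rho&=&\log\eta-\frac{A}{\eta^2}+\frac{S}{2\eta^2}-\frac{A^2}{\eta^4}\\
\rho&=&\eta-\frac{A}{\eta}+\frac{S}{2\eta}-\frac{A^2}{2\eta^3}\\
\log\frac{h+\rho}{2}&=&-\frac{A'}{2\eta}+\frac{S}{4\eta}-\frac{A^2}{4\eta^3}-\frac{A'^2}{8\eta^2}.
\end{eqnarray*}
Therefore:
$$
\varphi=-3\log\eta+\alpha|v|^2-\beta m-\bar\beta\bar m+\varphi_4+O(|v|^6),
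$$
where
$$
\alpha=\frac{p}{\eta^2},\qquad
\beta=\frac{(2+s)\bar u}{\eta^2},\qquad
\varphi_4=\frac{5+s}{2\eta^4}A^2-\frac{1}{4\eta^2}A'^2-\frac{2+s}{2\eta^2}S .
$$
The parts of bidegree $(2,2)$ in $(v,\bar v)$ of $A^2$ and $A'^2$ are
$(1+s)^2|v|^4+2s|m|^2$ and $4|v|^4+2s|m|^2$. So the corresponding part of $\varphi_4$ is $P|v|^4+Q|m|^2$, with:
\begin{eqnarray*}
P&=&\frac{(5+s)(1+s)^2-(4+s)\eta^2}{2\eta^4}\ =\ \frac{1+18s+5s^2}{2\eta^4}\\
Q&=&\frac{s(5+s)+\eta^2}{\eta^4}\ =\ \frac{(1+s)(1+2s)}{\eta^4}.
\end{eqnarray*}

At $(u,0)$, the complex Hessian of $\varphi$ is diagonal. Its entries are $g=3/\eta^2$ in the direction $u$ and $\alpha$ in the directions $v_j$. They are positive, so $\omega_e$ is K\"ahler and $\|\zeta\|^2=x+y$. For $\zeta=(\xi,v)$, the other derivatives which appear in (\ref{kappa}) are:
\begin{eqnarray*}
\varphi_{\zeta\zeta\bar\zeta\bar\zeta}&=&g_{u\bar u}|\xi|^4+4\alpha_{u\bar u}|\xi|^2|v|^2-4\re\left(\beta_{\bar u\bar u}\,\bar\xi^2m\right)+4P|v|^4+4Q|m|^2\\
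\varphi_{\zeta\zeta\bar u}&=&g_u\xi^2-2\beta_{\bar u}m\\
\varphi_{\zeta\zeta\bar v_j}&=&2\alpha_u\xi v_j .
\end{eqnarray*}
Hence, if $\|\zeta\|=1$:
\begin{eqnarray*}
\kappa(\zeta)&=&\frac12\,g\,(\log g)_{u\bar u}|\xi|^4+2\alpha\,(\log\alpha)_{u\bar u}|\xi|^2|v|^2+2P|v|^4\\
&&-\,2\re\left(\Big(\beta_{\bar u\bar u}-\frac{g_{\bar u}}{g}\beta_{\bar u}\Big)\bar\xi^2m\right)
+2\left(Q-\frac{|\beta_{\bar u}|^2}{g}\right)|m|^2 .
\end{eqnarray*}
It remains to compute the coefficients. We have:
$$
(\log g)_{u\bar u}=\frac{2}{\eta^2},\qquad
(\log\alpha)_{u\bar u}=\frac2{\eta^2}+\frac5{p^2},\qquad
\frac{g_{\bar u}}{g}=\frac{2u}{\eta},
$$
$$
\beta_{\bar u}=\frac{2+4s}{\eta^3},\qquad
\beta_{\bar u\bar u}=\frac{(10+8s)u}{\eta^4},
$$
and consequently:
$$
\beta_{\bar u\bar u}-\frac{g_{\bar u}}{g}\beta_{\bar u}=\frac{6u}{\eta^4},\qquad
Q-\frac{|\beta_{\bar u}|^2}{g}=-\frac{(1+2s)p}{3\eta^4}.
$$
Now take $u\in[0,1)$. Since $|m|\leq|v|^2$, we can write $|m|=\tau|v|^2$ with $\tau\in[0,1]$, and $\bar\xi^2m=\tau|\xi|^2|v|^2e^{i\vartheta}$. Substituting $|\xi|^2=\eta^2x/3$ and $|v|^2=\eta^2y/p$, we obtain (\ref{formula}).
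\end{proof}

Remark. When $u$ tends to $1$, the right-hand side of (\ref{formula}) tends to
$\frac23-\frac13|x+\tau e^{i\vartheta}y|^2$. The range of this expression is $[\frac13,\frac23]$, as for $\omega_\infty$. This agrees with the asymptotics obtained in Section \ref{cutoff}.

\subsection{Pinching of the model}

\begin{lem}\label{bounds}
The form $\omega_e$ satisfies
$$
\frac5{16}<\frac{61}{192}\leq\kappa\leq\frac{23}{15}<\frac{25}{16}.
$$
\end{lem}

\begin{proof}
We use (\ref{formula}), where $x,y\geq0$, $x+y=1$ and $s=u^2$.

\medskip

{\it Lower bound.} The right-hand side of (\ref{formula}) is smallest when $\tau=\cos\vartheta=1$. We subtract $\frac13=\frac13(x+y)^2$ and we use the identities:
\begin{eqnarray*}
p^2+5\eta^2-6up&=&6(1-u)(1-5u^3)\\
3(1+18s+5s^2)-2(1+2s)p-p^2&=&30s(1-s).
\end{eqnarray*}
This gives:
$$
\kappa-\frac13\geq\frac{1-u}{p^2}\left(Ey^2-Fxy\right),
\qquad E=10u^2(1+u),\quad F=4(5u^3-1).
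$$
If $F\leq0$ then $\kappa\geq\frac13$. Assume $F>0$. Since $E-F=4+10u^2(1-u)>0$, we have:
$$
Ey^2-Fxy=(E+F)y^2-Fy\geq-\frac{F^2}{4(E+F)}\geq-\frac F8 .
$$
Moreover $F\leq4(5u^3-u)=4u(p-2)$. Hence:
$$
\kappa\geq\frac13-\frac12\,u(1-u)\,\frac{p-2}{p^2}
\geq\frac13-\frac12\cdot\frac14\cdot\frac18=\frac{61}{192}.
$$

\medskip

{\it Upper bound.} Set $d=\eta/p\in(0,1]$. Then $1/p=(1+5d)/6$ and $s/p=(1-d)/6$, so that:
$$
\frac{1+18s+5s^2}{p^2}=\frac{2+6d-5d^2}{3}.
$$
The sum of the two terms of (\ref{formula}) which involve $\tau$ is at most:
$$
\frac1p\left(4ux\,(\tau y)-\frac23(\tau y)^2\right)\leq\frac{6s}{p}\,x^2=(1-d)x^2 .
$$
Therefore:
$$
3\kappa\leq(4-3d)x^2+(4+10d^2)xy+(2+6d-5d^2)y^2 .
$$
We subtract $\frac{23}5=\frac{23}5(x+y)^2$ and we set $c=5d^2-\frac{13}5$:
$$
3\kappa-\frac{23}{5}\leq-\left(\frac35+3d\right)x^2+2cxy-\left(\frac{13}5-6d+5d^2\right)y^2 .
$$
Both expressions in parentheses are positive, the second one being $5(d-\frac35)^2+\frac45$. So the right-hand side is negative if $c\leq0$. If $c>0$, the inequality $2xy\leq\frac32x^2+\frac23y^2$ gives:
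$$
3\kappa-\frac{23}5\leq-(1-d)\left(\frac32(3+5d)x^2+\frac13(13-5d)y^2\right)\leq0 .
$$
In both cases $\kappa\leq\frac{23}{15}$.
\end{proof}

\subsection{Cutting off far from the mirror}\label{cutoff}

Consider the following $\sigma_e$-invariant function on $\D$:
$$
t=\frac{|\la Z,e\ra|^2}{\la Z,\bar Z\ra}=\frac{|w|^2}{\nu}.
$$
It vanishes exactly on $\Delta_e$.

\begin{lem}\label{function t}
The function $t$ has the following properties, with bounds independent of $e$.
\begin{enumerate}
\item
For every $T>0$, the distance to $\Delta_e$ is bounded on the set $\{t\leq T\}$.
\item
In every centered chart whose center satisfies $t\geq1$, the derivatives of $\log t$ of orders $1$ to $4$ at the origin are bounded by a constant which depends only on $n$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{normal form}), a given point of $\D$ can be written $[W_0+u\bar W_0\pm\sqrt{2u}\,e]$ with $0\leq u<1$. At this point $t=2u/(1-u)^2$, so the condition $t\leq T$ keeps $u$ away from $1$. The point lies on the holomorphic disk
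$$
w\mapsto\left[W_0+\tfrac12w^2\bar W_0+we\right],\qquad|w|<\sqrt2,
$$
whose center belongs to $\Delta_e$. Along this disk, $\nu=(1-\frac12|w|^2)^2$. Hence the disk lies in $\D$, and its induced metric depends neither on $W_0$ nor on $e$. The length of the segment from $0$ to $\pm\sqrt{2u}$ is thus bounded in terms of $T$. This proves the first property.

Now consider a centered chart at $[Z_0]$. Set $a=\la Z_0,e\ra$ and define $b\in\R^n$ by $\la z,e\ra=b\cdot z$. Then $t(0)=|a|^2$ and $-1=\la e,e\ra=2|a|^2-|b|^2$. If $|a|\geq1$, it follows that $|b|\leq\sqrt3\,|a|$. In the chart:
$$
\log t=\log|a|^2+\log\left|1+\frac{b\cdot z}{a}+\frac{\bar a}{2a}\,z\cdot z\right|^2-\log\nu .
$$
The polynomial in the second term has bounded coefficients, and $\nu$ is the same function in all centered charts. This proves the second property.
\end{proof}

Let $\widetilde\omega_e$ be the pull-back of $\omega_e$ to $\D$. We compare it with $\omega_\infty$. Set $r=\sqrt{1+2t}$. Since $|q|=\nu t$ and $h=\nu(1+t)$, we have:
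$$
\rho=\nu r,\qquad h+\rho=\tfrac12\,\nu\,(1+r)^2 .
$$
Hence, up to an additive constant:
$$
\varphi=-\log\nu-3\log r+4\log(1+r).
$$
Outside the mirror, $\nu=2|w|^2/(r^2-1)$. We use this relation to rewrite $\varphi$, again up to a constant:
$$
\varphi=-\tfrac32\log\nu+\tfrac12\log|w|^2+\psi(t),
$$
where
$$
\psi(t)=4\log\left(1+\frac1r\right)-\frac12\log\left(1-\frac1{r^2}\right).
$$
The function $\log|w|^2$ is pluriharmonic where $w\neq 0$. Therefore:
\begin{equation}\label{difference}
\widetilde\omega_e=\omega_\infty+\ddb\,\psi(t)\qquad\mbox{on }\D\setminus\Delta_e .
\end{equation}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $T\geq1$, set $\psi_T(t)=\chi(t/T)\psi(t)$ and:
$$
\widetilde\theta_e=\left\{
\begin{array}{ll}
\widetilde\omega_e&\mbox{on }\{t<T\}\\
\omega_\infty+\ddb\,\psi_T(t)&\mbox{on }\{t>0\}.
\end{array}\right.
$$
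By (\ref{difference}), the two definitions agree on the overlap. The form $\widetilde\theta_e$ is $\sigma_e$-invariant and equals $\widetilde\omega_e$ near the mirror. So it is the pull-back of a smooth closed $(1,1)$-form $\theta_e$ on $\Omega_e$. We will check that, for large $T$, these forms satisfy Theorem \ref{folding}.

\medskip

On $\{t<T\}$, the form $\theta_e$ is K\"ahler and satisfies property 1, by Lemmas \ref{curvature} and \ref{bounds}.

Consider the region $\{t\geq T\}$. The function $\psi$ is a smooth function of $1/r\in[0,1)$ which vanishes at $0$. Moreover
$$
t\frac{d}{dt}\left(\frac1r\right)=-\frac1{2r}\left(1-\frac1{r^2}\right).
$$
It follows that there is a constant $C$, independent of $T$, such that:
$$
\left|\left(t\frac{d}{dt}\right)^j\psi_T(t)\right|\leq\frac{C}{\sqrt t}\qquad\mbox{for }t\geq1\mbox{ and }0\leq j\leq4 .
$$
Take a centered chart at a point where $t\geq T$, and regard $\psi_T$ as a function of $\log t$. By the chain rule and the second part of Lemma \ref{function t}, the derivatives of $\psi_T(t)$ of order at most $4$ at the origin are $O(T^{-1/2})$, uniformly in the point and in $e$.

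The potential $-\frac32\log\nu$ of $\omega_\infty$ is the same in all centered charts. A K\"ahler metric and its curvature at a point depend continuously on the $4$-jet of the potential. Hence, for large $T$, the form $\theta_e$ is K\"ahler on $\{t\geq T\}$ and satisfies there:
$$
\tfrac13-O(T^{-1/2})\leq\kappa\leq\tfrac23+O(T^{-1/2}).
$$
We fix $T$, depending only on $n$, so large that these bounds lie in $[\frac5{16},\frac{25}{16}]$. Then property 1 holds on the whole of $\Omega_e$.

We have $\widetilde\theta_e=\omega_\infty$ on $\{t\geq2T\}$, so property 2 follows from the first part of Lemma \ref{function t}. Finally, the construction involves only the form $\la.,.\ra$, the root $e$, and the fixed data $\chi$ and $T$. This gives property 3, and Theorem \ref{folding} is proved.

\end{document}
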